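\documentclass[leqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\N}{\mathcal N}
\newcommand{\G}{\mathcal G}
\newcommand{\Hm}{\mathcal H}
\newcommand{\al}{\alpha}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[An arithmetic zero--infinity law]{An arithmetic zero--infinity law for the spectral measure of the subcritical almost Mathieu operator}
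\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the Hausdorff measure, in every gauge of logarithmic type, of the level sets of the lower local dimension of the spectral measure of the almost Mathieu operator. The result holds for all phases, all levels in $[1/2,1)$ and all couplings $0<\lambda<e^{-2\beta(\al)}$. The measure is zero or infinite according as an explicit series built from the continued fraction of $\al$ converges or diverges. This contains the theorem of Cao, Li, Wang and Zhou, which treats Diophantine frequencies and the gauges $(-\log r)^{-s}$. We also show that the multifractal picture changes at $\lambda=e^{-2\beta(\al)}$. Below this value the spectral measure is H\"older continuous. Above it, a generic energy has lower local dimension zero.
\end{abstract}

\maketitle

\section{Introduction}

Since the early 1980s, much of the theory of almost periodic Schr\"odinger operators has grown around the almost Mathieu operator
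\[
(H_{\lambda,\al,\theta}u)(n)=u(n+1)+u(n-1)+2\lambda\cos2\pi(\theta+n\al)\,u(n).
\]
We take the frequency $\al$ irrational, the phase $\theta\in\T=\R/\Z$, and the coupling subcritical, $0<\lambda<1$. The spectrum $\Sigma$ is then a Cantor set \cite{AJ09}, and the spectral measure $\mu=\frac12(\mu_{\delta_0}+\mu_{\delta_1})$ is absolutely continuous \cite{A08}. Neither fact depends on the arithmetic of $\al$.

Finer information is carried by the lower local dimension and its level sets,
\[
\underline d_\mu(E)=\liminf_{r\to0}\frac{\log\mu(B(E,r))}{\log r},\qquad
\Sigma(d)=\{E\in\Sigma:\underline d_\mu(E)=d\}.
\]
We write $d_\mu(E)$ when the limit exists. Tang and Kohmoto \cite{TK} predicted that energies with $d_\mu(E)=1$ dominate. For Diophantine $\al$, Li, You and Zhou \cite{LYZ} computed $\underline d_\mu(E)\in[1/2,1]$ from the resonances of the integrated density of states (IDS) $\N(E)$. Using that formula, Cao, Li, Wang and Zhou \cite{CLWZ} proved that, for Diophantine $\al$, $d\in[1/2,1)$ and $\omega_s(r)=(-\log r)^{-s}$,
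\begin{equation}\label{old}
\Hm^{\omega_s}(\Sigma(d))=0\ \text{ if }s>1,\qquad \Hm^{\omega_s}(\Sigma(d))=\infty\ \text{ if }0<s\le1 .
\end{equation}
Here $\Hm^\omega$ is the Hausdorff measure with gauge $\omega$. More recently, Wang and Zhou \cite{WZ} described the spectral density near the gap edges, again for Diophantine $\al$.

For Liouville frequencies the level sets have not, to our knowledge, been measured. Let $a_n$ and $p_n/q_n$ be the partial quotients and convergents of $\al$, and put
\[
\beta=\beta(\al)=\limsup_{n\to\infty}\frac{\log q_{n+1}}{q_n}.
\]
Han and Schlag \cite{HS} proved that the IDS is H\"older continuous if $|\log\lambda|>4\beta$. Avila, Last, Shamis and Zhou \cite{ALSZ} proved that it is not if $|\log\lambda|<2\beta/3$. In the latter range $\mu$ fails to be H\"older continuous for generic $\theta$ \cite{WZ}.

\subsection{Multifractal formalism in logarithmic gauges}
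A \emph{gauge} is a non-decreasing function $\omega$ on $[0,\infty)$, positive on $(0,\infty)$, with $\omega(0)=\omega(0+)=0$. It is of \emph{logarithmic type} if
\[
\omega(r)\le C\omega(r^2)\qquad(0\le r\le1).
\]
This class contains the gauges $\omega_s$ and their corrections by iterated logarithms, all taken to be constant away from a neighbourhood of $0$. Define
\begin{equation}\label{series}
S_\al(\omega)=\sum_{n\ge1}\mathfrak s_n,\qquad
\mathfrak s_n=q_n\min_{0\le M\le a_{n+1}}\Big[\omega\Big(\frac M{q_{n+1}}\Big)+\sum_{m=M+1}^{a_{n+1}}\omega(e^{-mq_n})\Big],
\end{equation}
where $M$ is an integer.

\begin{theorem}\label{main}
Let $0<\lambda<e^{-2\beta(\al)}$ and $\theta\in\T$, and let $\omega$ be a gauge of logarithmic type.
\begin{enumerate}
\item If $S_\al(\omega)<\infty$, then $d_\mu(E)=1$ for $\Hm^\omega$-almost every $E\in\Sigma$. In particular $\Hm^\omega(\Sigma(d))=0$ for all $d\ne1$.
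\item If $S_\al(\omega)=\infty$, then $\Hm^\omega(\Sigma(d)\cap O)=\infty$ for every $d\in[1/2,1)$ and every open interval $O$ that meets $\Sigma$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor}
Let $0<\lambda<e^{-2\beta(\al)}$, $\theta\in\T$ and $d\in[1/2,1)$.
\begin{enumerate}[label=(\alph*)]
\item The dichotomy \eqref{old} holds. Moreover $\dim_H\Sigma(d)=0$ and $\dim_H\Sigma(1)=1$.
\item Suppose $\log\log q_{n+1}=o(\log q_n)$, as is the case for Diophantine $\al$. For every $\omega$ of logarithmic type, $\Hm^\omega(\Sigma(d))$ is zero or infinite according as $\int_0^1\omega(r)\,dr/r$ converges or diverges.
\item Let $\omega_*(r)=(\log\frac1r\,\log\log\frac1r)^{-1}$. Then $\Hm^{\omega_*}(\Sigma(d))=\infty$ for Diophantine $\al$, while $\Hm^{\omega_*}(\Sigma(d))=0$ if $q_n^{-1}\log q_{n+1}$ has a positive limit.
\end{enumerate}
\end{corollary}

Thus the size of the level sets depends on the frequency, although the gauges $\omega_s$ do not detect this. The next result shows that the bound on $\lambda$ marks a real transition.

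\begin{theorem}\label{sharp}
Let $\al$ be irrational and $\theta\in\T$.
\begin{enumerate}
\item If $0<\lambda<e^{-2\beta(\al)}$, then $\mu$ and $\N$ are H\"older continuous, uniformly in $\theta$. In particular $\inf_E\underline d_\mu(E)>0$.
\item If $e^{-2\beta(\al)}<\lambda<1$, then $\Sigma(0)$ contains a dense $G_\delta$ subset of $\Sigma$, and $\N$ is not H\"older continuous on any open interval that meets $\Sigma$.
\end{enumerate}
\end{theorem}

\begin{remark}
By Aubry duality the statements on $\N$ extend to $\lambda>1$. So the IDS is H\"older continuous if $|\log\lambda|>2\beta$ and is not if $0<|\log\lambda|<2\beta$. Apart from the transition point, this closes the interval left between \cite{HS} and \cite{ALSZ}. The same threshold governs localization at completely resonant phases, by work of Liu \cite{Liu25,Liu26}, which we do not use.
\end{remark}

\begin{remark}
We do not treat $\lambda=e^{-2\beta}$, and we do not measure the level sets above the threshold. When $0<2\beta<-\log\lambda$, we do not decide whether values $\underline d_\mu(E)<1/2$ occur.
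\end{remark}

\subsection{Ideas of the proof and reduction to the geometry of the gaps}
The formula of \cite{LYZ} is not available for our frequencies. We use instead the classical product formula for a reflectionless Green function \cite{Cr,SY}, which is also the starting point of \cite{WZ}. It expresses $\underline d_\mu(E)$ through the spectral gaps near $E$.

For $j\ne0$ let $G_j$ be the open gap, possibly empty, on which $\N\equiv j\al\bmod1$. The spectral input is the following.

\begin{proposition}\label{gaps}
Let $0<\lambda<e^{-2\beta(\al)}$. There are $\gamma,c_1\in(0,1)$ and $C,C_*\ge2$ such that:
\begin{enumerate}[label=(\roman*)]
\item $\N(E+r)-\N(E-r)\le Cr^\gamma$ and $\mu(B(E,r))\le Cr^{\gamma/2}$ for all $E,\theta$ and $r>0$. If $E\in\Sigma$ and $r\le1/C$, then $\N(E+r)-\N(E-r)\ge r^4$.
\item $|G_j|\le Ce^{-c_1|j|}$ for all $j\neq0$.
\item If $k>0$ is large, $E\in\Sigma$ and $\N(E)\equiv k\al\bmod 1$, then $|B(E,e^{-k})\setminus\Sigma|\ge e^{-2C_*k}$.
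\end{enumerate}
\end{proposition}

Two-sided exponential bounds on the gaps are known for Diophantine $\al$ \cite{LYZZ,GYZ}, and (ii) is known for $\lambda<e^{-C\beta}$ with a large constant $C$ \cite{LS}. To reach $2\beta$ we combine a large deviation bound, obtained from the zeros of a determinant in the spirit of \cite{HS}, with a finite-scale version of the growth criterion for uniform hyperbolicity \cite{Yo}. Part (iii) is a quantitative form of Puig's Wronskian argument \cite{Pu,AJ10}.

Two further issues arise when $q_{n+1}$ is much larger than $q_n$. First, the points $k\al$ with $q_n\le k<q_{n+1}$ form $q_n$ arithmetic progressions. An initial part of each progression may be cheaper to cover by one interval, and this gives the minimum in \eqref{series}. Such covers are familiar from shrinking targets for rotations \cite{KRW}, where no general criterion for Hausdorff measure seems to be known \cite{HHL}. The exact approximation theorem of \cite{TTWW} assumes local ubiquity and separation, which we do not have.

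Second, the labels $k$ that we need may resonate with labels of size $q_n$, and this could change the local dimension. We show that the resonance is harmless if $k\bmod q_n$ is close to $q_n/2$. This uses $\lambda^{q_n/2}\ll1/q_{n+1}$, which is again the condition $\lambda<e^{-2\beta}$. The Cantor construction then follows the general scheme of \cite{BV,CLWZ}.

For Theorem \ref{sharp}(2) we follow \cite{ALSZ} in studying the band edges of periodic approximants. The gain comes from using the edges with label close to $q_n/2$, where the monodromy matrix is close to $\pm I$.

\section{Proof of Proposition \ref{gaps}}

\subsection{Preliminaries}\label{prelim}
This subsection applies to all irrational $\al$ and all $0<\lambda<1$. Write $H_\theta=H_{\lambda,\al,\theta}$, $L_0=-\log\lambda$, $e(x)=e^{2\pi ix}$ and $\|x\|=\dist(x,\Z)$. For a $1$-periodic function, $\|f\|_h$ is its supremum on $|\Im\theta|<h$, and $\|f\|_0$ is its supremum on $\R$. Constants $c,C>0$ may depend on $\lambda$ and $\al$. Recall that $q_{n+2}\ge2q_n$ and
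\begin{equation}\label{cf}
\frac1{2q_{n+1}}<|q_n\al-p_n|<\frac1{q_{n+1}},\qquad \|j\al\|>\frac1{2q_n}\quad(0<|j|<q_n).
\end{equation}

Let
\[
A(z,\theta)=\begin{pmatrix}z-2\lambda\cos2\pi\theta&-1\\1&0\end{pmatrix},\qquad A_n(z,\theta)=A(z,\theta+(n-1)\al)\cdots A(z,\theta),
\]
and let $L(z)$ be the Lyapunov exponent. For $z\notin\Sigma$ let $u_\pm$ solve $H_\theta u=zu$ and decay at $\pm\infty$. The Green function is
\begin{equation}\label{green}
G_\theta(n,m;z)=\frac{u_-(\min(n,m))\,u_+(\max(n,m))}{u_+(0)u_-(-1)-u_+(-1)u_-(0)},\qquad g_\theta(z):=G_\theta(0,0;z).
\end{equation}
We use the following known facts; see \cite{DF} for (F1) and (F2).
\begin{enumerate}[label=(F\arabic*)]
\item $L(z)=\int\log|E'-z|\,d\N(E')$, and $L(E+i\eps)\ge c\eps$ for $0<\eps\le1$. For $\Im z>0$, the function $m_+(\theta)=-u_+(1)/u_+(0)$ has positive imaginary part, and
\[
\int_\T\log m_+\,d\theta=-\Phi(z),\qquad\Phi(z):=\int\log(E'-z)\,d\N(E').
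\]
\item $\N$ is continuous and $d\N$ has support $\Sigma$. Lift the action of $\left(\begin{smallmatrix}a&-1\\1&0\end{smallmatrix}\right)$ on angles continuously in $a$, so that it is translation by $\pi/2$ at $a=0$. Then the mean displacement per step at energy $E$ is $\pi(1-\N(E))$. Every bounded gap is one of the $G_j$. For $E\in G_j$, the map $\theta\mapsto[u_+(0):u_+(-1)]\in\R\mathbb P^1$ has degree $\pm j$.
\item For $E\in\Sigma$ and $|y|\le L_0/2\pi$, the cocycle $A(E,\cdot+iy)$ has zero Lyapunov exponent \cite{BJ}, \cite[Appendix A]{A15}.
\item As $L=0$ on $\Sigma$, for a.e.\ $\theta$ we have $\Re g_\theta(E+i0)=0$ at a.e.\ $E\in\Sigma$ \cite{Si}.
\end{enumerate}

Note that $\Sigma\subset(-4,4)$. Put $\G=[-5,5]\setminus\Sigma$, and let $G_0$ be the union of its two outer components. Let $\xi_\theta(E)=\frac1\pi\arg g_\theta(E+i0)\in[0,1]$. Since $g_\theta(z)$ is continuous in $\theta$, the function $\xi_\theta$ is weak-$*$ continuous in $\theta$. Hence (F4) gives $\xi_\theta=\frac12$ a.e.\ on $\Sigma$ for every $\theta$. The exponential representation of Herglotz functions then reads
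\begin{equation}\label{product}
g_\theta(z)=\frac i{\sqrt{25-z^2}}\exp\int_\G\frac{\xi_\theta(E')-\frac12}{E'-z}\,dE',\qquad\Im z>0 .
\end{equation}
Consequently, for $|\Re z|\le4$ and $0<\Im z\le1$,
\begin{equation}\label{Lam}
\big|\log|g_\theta(z)|\big|\le C+\sum_{j\in\Z}\Lambda_j(z),\qquad \Lambda_j(z):=\frac12\int_{G_j}\frac{dE'}{|E'-z|}.
\end{equation}
If $\Gamma$ is an interval and $E$ is not an interior point of it, then
\begin{equation}\label{one}
\frac12\int_\Gamma\frac{dE'}{|E'-E-i\eps|}\le\frac12\log\Big(1+\frac{2|\Gamma|}{\max(\eps,\dist(E,\Gamma))}\Big).
\end{equation}

\subsection{The dual operator}
For the rest of this section $L_0>2\beta$. Let
\[
(\hat H_xu)(j)=\lambda u(j+1)+\lambda u(j-1)+2\cos2\pi(x+j\al)\,u(j).
\]
The unitary map $\psi\mapsto\sum_n\int\psi(\theta,n)e(-j\theta-nx-jn\al)\,d\theta$ of $L^2(\T\times\Z)$ conjugates the family $H_\theta$ to the family $\hat H_x$ and fixes $\delta_0$. So $\hat H_x$ has spectrum $\Sigma$ and IDS $\N$, and its Green function satisfies
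\begin{equation}\label{dual}
\Big|\int_\T G_\theta(n,0;z)e(-j\theta)\,d\theta\Big|\le\int_\T|\hat G_x(j,0;z)|\,dx .
\end{equation}
Let $T_x(b,a)\in SL(2,\mathbb C)$ send $(u(a),u(a-1))$ to $(u(b),u(b-1))$ for solutions of $\hat H_xu=zu$. The next two lemmas are uniform in $|z|\le6$.

\begin{lemma}\label{ldt}
There is $c_0>0$ such that, for large $n$, $\|T_x(n,0)\|\ge e^{c_0n}$ outside a set of $x$ of measure at most $e^{-c_0n}$.
\end{lemma}

\begin{proof}
The upper left entry $f(x)$ of $T_x(n,0)$ is a Laurent polynomial in $e(x)$, and $|f(x)|=\lambda^{-n}\prod_{l=1}^{2n}|e(x)-\zeta_l|$. Fix a small $\delta>0$ and put $m=\lfloor\delta n\rfloor$. Discard all $x$ with $|e(x+j\al)-\zeta_l|<e^{-\delta m}$ for some $l$ and some $0\le j<m$. They form a set of measure at most $Cn^2e^{-\delta m}$. We claim that for the remaining $x$ and each $\zeta=\zeta_l$,
\begin{equation}\label{birk}
\sum_{0\le j<m}\log|e(x+j\al)-\zeta|\ge-(\beta+C\delta)m .
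\end{equation}

We may assume $|\zeta|\le2$. Write $\log s=\log\max(s,\delta)-\log^+(\delta/s)$. The functions $\log\max(|e(\cdot)-\zeta|,\delta)$ are equicontinuous and have non-negative mean. So their Birkhoff sums are at least $-o(m)$.

For the singular part, let $q\le m<q'$ be consecutive denominators. Split the indices into $\lceil m/q\rceil$ blocks of at most $q$ consecutive integers. By \eqref{cf}, for $l'\ge2$ the $l'$-th closest point of a block is at distance at least $cl'/q$ from $\zeta$. These points contribute at most $C\delta q$ per block. The closest point of the whole orbit contributes at most $\delta m$. The closest points of the other blocks number at most $m/q$, and each is at distance at least $c/q'$ from $\zeta$. They contribute at most $(m/q)\log(Cq')\le(\beta+o(1))m$. This proves \eqref{birk}.

Replacing $x$ by $x+\al$ changes $\log\|T_x(n,0)\|$ by at most $C$. Therefore
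\[
\log\|T_x(n,0)\|\ge\frac1m\sum_{0\le j<m}\log|f(x+j\al)|-Cm\ge(L_0-2\beta-C\delta)n .
\]
It remains to take $\delta$ small.
\end{proof}

\begin{lemma}\label{param}
For large $n$ and all $x$ outside a set of measure at most $e^{-cn}$, there is $v$ supported in $[-n,n]$ with $\|v\|\le e^{Cn}$ and $\|(\hat H_x-z)v-\delta_0\|\le e^{-cn}$.
\end{lemma}

\begin{proof}
Fix a small $\delta>0$. By Lemma \ref{ldt}, outside a set of exponentially small measure,
\begin{equation}\label{all}
\|T_x(b,a)\|\ge e^{c_0(b-a)}\quad\text{whenever }-n\le a<b\le n,\ b-a\ge\delta n .
\end{equation}
Fix such an $x$, write $T_m=T_x(m,0)$, and let $s_m$ be a unit vector with $\|T_ms_m\|=\|T_m\|^{-1}$. The quantity $|\det(s,s')|$ is a metric on directions, and
\[
|\det(s_m,s_{m\pm1})|\le\|T_ms_m\|\,\|T_ms_{m\pm1}\|\le C\|T_m\|^{-2}.
\]
Put $R=e^{c_0n/5}$, and let $b$ be the largest integer in $[0,n]$ with $\|T_b\|\le R$. Then $b<n$ and $\|T_b\|\ge R/C$, so $b\ge\delta n$ if $\delta$ is small. Summing the last display gives $|\det(s_b,s_n)|\le CnR^{-2}$. Hence $\|T_bs_n\|\le Cn/R$. In the same way there is $a\in[-n,0)$ with $\|T_a\|\le R$ and $\|T_as_{-n}\|\le Cn/R$.

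Suppose that $|\det(s_n,s_{-n})|\le R^{-2}$. Then also $\|T_as_n\|\le Cn/R$. Let $\Xi\in SL(2,\mathbb C)$ multiply $s_n$ by $R$ and its orthogonal complement by $1/R$. Both $T_a\Xi$ and $T_b\Xi$ have norm at most $Cn$. So $T_x(b,a)=(T_b\Xi)(T_a\Xi)^{-1}$ has norm at most $Cn^2$, contrary to \eqref{all}.

Thus $|\det(s_n,s_{-n})|>R^{-2}$. Let $v_\pm$ be the solutions with initial data $s_{\pm n}$, and put
\[
v(j)=\frac{v_-(\min(j,0))\,v_+(\max(j,0))}{\lambda\det(s_n,s_{-n})}\quad(-n\le j<n),\qquad v(j)=0\text{ otherwise}.
\]
The error $(\hat H_x-z)v-\delta_0$ comes only from the two ends. As $\|T_{\pm n}s_{\pm n}\|\le e^{-c_0n}$, its norm is at most $CR^2e^{-c_0n}$.
\end{proof}

\subsection{Proof of (i) and (ii)}
Take $n=|j|-1$ in Lemma \ref{param} and apply the resolvent to the error. This gives $\int|\hat G_x(j,0;z)|\,dx\le Ce^{-c|j|}/\dist(z,\Sigma)$. By \eqref{dual} and covariance, there is $h_0>0$ such that the Green function is holomorphic in $|\Im\theta|<h_0$, with
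\begin{equation}\label{strip}
\|G_{\cdot}(n,m;z)\|_{h_0}\le C/\dist(z,\Sigma)\qquad(n,m\in\Z,\ |z|\le6).
\end{equation}

Lemma \ref{param} also gives $\|1_{B(E,r)}(\hat H_x)\delta_0\|\le re^{Cn}+e^{-cn}$ off the exceptional set. Taking $n$ to be a small multiple of $|\log r|$ and integrating in $x$, we see that $\N$ is $\gamma$-H\"older for some $\gamma\in(0,1)$. Hence $|\Phi'(E+i\eps)|\le C\eps^{\gamma-1}$, and by (F3)
\begin{equation}\label{Phi}
\Phi(E+i\eps)=-i\pi\N(E)+O(\eps^\gamma)\qquad(E\in\Sigma).
\end{equation}

The function $\theta\mapsto\Im g_\theta(E+i\eps)$ is positive with mean at most $C\eps^{\gamma-1}$. Its $j$-th Fourier coefficient is therefore bounded by $C\eps^{\gamma-1}$, and also by $C\eps^{-1}e^{-c|j|}$. Taking geometric means and summing gives $\Im g_\theta(E+i\eps)\le C\eps^{\gamma/2-1}$. This is the bound on $\mu$.

For the lower bound in (i) we argue as in \cite{A08}. Let $E\in\Sigma$ and $\eps=r^3$. By (F1) and (F3),
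\[
c\eps\le\int\log\Big(1+\frac{\eps^2}{(E'-E)^2}\Big)d\N(E').
\]
The regions $|E'-E|\ge r$ and $|E'-E|\le\eps^{2/\gamma}$ contribute $o(\eps)$. Between them the integrand is at most $C|\log r|$. So $\N(E+r)-\N(E-r)\ge cr^3/|\log r|\geq r^4$.

For (ii), let $E$ be the midpoint of $G_j$. By (F2) and \eqref{green}, $g_\theta(E)$ has at least $|j|$ zeros on $\T$. There is also a phase with $u_+(0)=u_+(-1)$, and there $|g_\theta(E)-g_{\theta-\al}(E)|=1$. Hence $\|g_\cdot(E)\|_0\ge\frac12$. Jensen's inequality and \eqref{strip} give $|j|\le C\log(C/|G_j|)$. \qed

\subsection{Proof of (iii)}
Put $r=e^{-k}$, $\eps=e^{-C_*k}$ and $z=E+i\eps$. Suppose that $|\G\cap B(E,r)|\le\eps^2$. We shall reach a contradiction by taking first $C_*$ and then $k$ large. The constants $c,C,h$ below do not depend on $C_*$ or $k$.

\smallskip
\noindent\textbf{Step 1: an improved bound in a strip.}
For real $\theta$ define $\tilde g_\theta$ by \eqref{product}, with $\G\setminus B(E,r)$ in place of $\G$. On the disc $|z'-E|\le r/2$ it is holomorphic and $cr\le|\tilde g_\theta|\le C/r$. On the part of this disc where $\Im z'\ge\eps$ we have $g_\theta=(1+O(\eps))\tilde g_\theta$.

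Let $g^{(j)}$ and $\tilde g^{(j)}$ be the Fourier coefficients in $\theta$. By \eqref{strip}, $|\tilde g^{(j)}|\le Cr^{-1}(e^{-c|j|}+\eps)$ on the disc $|z'-E-ir/4|\le r/16$. The two-constants theorem carries this bound to $z$, with an absolute exponent $\varkappa\in(0,1)$. Together with \eqref{strip} at $z$, we get
\[
|g^{(j)}(z)|\le C\min\big\{r^{-1}(e^{-c|j|}+\eps)^\varkappa,\ \eps^{-1}e^{-c|j|}\big\}.
\]
Use the first bound if $e^{-c|j|/2}\ge\eps$ and the second otherwise. It follows that $\|g_\cdot(z)\|_{2h}\le C/r$ for some fixed $h\in(0,h_0/2)$.

\smallskip
\noindent\textbf{Step 2: diagonalization.}
Let $\Pi(\theta)$ be the projection onto $(u_+(0),u_+(-1))$ along $(u_-(0),u_-(-1))$. By \eqref{green}, for $n\ge1$,
\[
\Pi=\begin{pmatrix}G(0,-1)&-g_\theta\\ g_{\theta-\al}&1-G(0,-1)\end{pmatrix},\qquad
A_n\Pi=\begin{pmatrix}G(n,-1)&-G(n,0)\\G(n-1,-1)&-G(n-1,0)\end{pmatrix}.
\]
So $\Pi$ extends to an invariant projection of rank one on the strip. From $\det\Pi=0$, Step 1 and \eqref{strip} we obtain
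\begin{equation}\label{Pi}
\|\Pi\|_{2h}\le C/r,\qquad\|A_n\Pi\|_{2h}\le C/\eps .
\end{equation}

Holomorphic line bundles over an annulus are trivial. Hence the range and kernel of $\Pi$ are spanned by periodic holomorphic vectors $U$ and $V$ with $\det(U,V)=1$. Pointwise, $\|U\|\,\|V\|=\|\Pi\|$. We normalize them by a subharmonicity argument (compare \cite{A23}). Let $\phi$ be the periodic harmonic function on $|\Im\theta|<h$ with boundary values $\log\|U\|$. The maximum principle gives $\log\|U\|\le\phi$ and $\log\|V\|\le\log(C/r)-\phi$. Write $\phi=\log|f|+b\Im\theta$, with $f$ periodic, holomorphic and without zeros, and $|b|\le2\pi$. After replacing $(U,V)$ by $(U/f,fV)$ we have
\[
cr\le\|U(\theta)\|,\ \|V(\theta)\|\le C/r\qquad(|\Im\theta|<h).
\]
By invariance, $AU=\tau\,U(\cdot+\al)$ and $AV=\tau^{-1}V(\cdot+\al)$, where $\big|\log|\tau|\big|\le Ck$.

On the real line $U_2V_2=g_{\theta-\al}(z)$, so $|U_2|\ge cr^2$. Let $m$ be the winding number of $U_2$. The convex function $y\mapsto\int\log|U_2(\theta+iy)|\,d\theta$ is at most $Ck$ for $|y|<h$. At $y=0$ it is at least $-Ck$ and has slope $-2\pi m$. Hence $|m|\le Ck$.

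For real $\theta$ we have $\tau(\theta)=-m_+(\theta-\al)U_2(\theta)/U_2(\theta+\al)$. So $\tau=e^\psi$, with $\psi$ periodic and holomorphic. By (F1) and \eqref{Phi},
\[
e^{\hat\psi(0)}=-e^{-\Phi(z)}e(-m\al)=e(x)+O(\eps^\gamma),
\]
where $x$ is real and $2x\equiv k'\al\bmod1$, with $k'=k-2m$.

\smallskip
\noindent\textbf{Step 3: the cohomological equation.}
If $F$ is periodic and holomorphic with $\Re F\le M$ on $|\Im\theta|<h$, then
\[
|\hat F(j)|\le C(M-\Re\hat F(0))e^{-2\pi h|j|}\qquad(j\ne0).
\]
Indeed, on each horizontal line the Fourier coefficients of $M-\Re F\geq0$ are bounded by its mean. With $F=\psi$ this gives $|\hat\psi(j)|\le Cke^{-2\pi h|j|}$.

Next take $F=\sum_{0\le l<n}\psi(\cdot+l\al)$. By \eqref{Pi}, $\Re F\le C|\log\eps|$, while $\Re\hat F(0)\ge-Cn\eps^\gamma$. Choosing $n\le1/\|j\al\|$ with $\|nj\al\|\ge1/4$, we find
\[
|\hat\psi(j)|\le C\big(|\log\eps|\,\|j\al\|+\eps^\gamma\big)e^{-2\pi h|j|}.
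\]
Define $\hat\chi(j)=\hat\psi(j)/(e(j\al)-1)$ if $\|j\al\|\ge\eps^\gamma$, and $\hat\chi(j)=0$ otherwise. Then $\psi=\hat\psi(0)+\chi(\cdot+\al)-\chi+O(\eps^\gamma|\log\eps|)$ on $\R$, and
\[
\|\chi\|_{h/2}\le C|\log\eps|\sum_{j\ne0}e^{-\pi h|j|}\min\Big(1,\frac1{C_*\|j\al\|}\Big).
\]
The last sum tends to zero as $C_*\to\infty$.

Put $\tilde U=e^\chi U$ and $\tilde V=e(-k'\theta)e^{-\chi}V$. Given $0<\sigma<\gamma/8$, we can take $C_*$ so large that both $Y=\tilde U$ and $Y=\tilde V$ satisfy
\begin{equation}\label{bloch}
\|Y\|_{h/2}\le\eps^{-\sigma},\qquad\|AY-e(x)Y(\cdot+\al)\|_0\le\eps^{\gamma/2}.
\end{equation}
Also $|\det(\tilde U,\tilde V)|=1$ on $\R$.

\smallskip
\noindent\textbf{Step 4: the Wronskian.}
Let $u$ and $v$ be the Fourier sequences of the first components of $\tilde U$ and $\tilde V$. By \eqref{bloch} they are bounded by $\eps^{-\sigma}e^{-\pi h|j|}$, and they solve $\hat H_xu=zu$ up to an error $C\eps^{\gamma/2}$ at each site. Summing the increments of their Wronskian from $+\infty$ gives
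\[
|u(1)v(0)-u(0)v(1)|\le C\eps^{\gamma/2-\sigma}\le\eps^{\gamma/4}.
\]
So there is a unit vector $(s,s')$ such that $y=su+s'v$ satisfies $|y(0)|,|y(1)|\le\eps^{\gamma/8}$. The difference equation now yields
\[
|y(j)|\le\min\big\{C^{|j|+1}\eps^{\gamma/8},\ 2\eps^{-\sigma}e^{-\pi h|j|}\big\}.
\]
Splitting the sum at a small multiple of $|\log\eps|$, we get $\sum_j|y(j)|\le C\eps^{c_2-\sigma}$. Here $c_2\in(0,\gamma/8)$ does not depend on $\sigma$ or $C_*$.

This bounds the first component of $s\tilde U+s'\tilde V$, and \eqref{bloch} then bounds the second. Thus $\|s\tilde U+s'\tilde V\|_0\le C\eps^{c_2-\sigma}$. But $|\det(\tilde U,\tilde V)|=1$ forces this norm to be at least $\eps^\sigma/2$. For $\sigma<c_2/2$ this is a contradiction. \qed

\section{Proof of Theorem \ref{main}}

Section \ref{s31} contains three lemmas. Section \ref{s32} constructs one generation of a Cantor set. The set itself is built in Section \ref{s33} and is given a mass distribution in Section \ref{s34}, which proves part (2). Part (1) and Corollary \ref{cor} are proved in Sections \ref{s35} and \ref{s36}. Constants may now depend on $\omega$.

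\subsection{Preliminaries}\label{s31}
Iterating the definition of logarithmic type gives $\omega(e^{-u})\ge c(u'/u)^C\omega(e^{-u'})$ for $u\ge u'\ge1$. Hence, for fixed $a,b>0$ and $0<r\le R\le1$,
\begin{equation}\label{gauge}
\omega(br^a)\le C_{a,b}\,\omega(r),\qquad r^a=o(\omega(r)),\qquad\frac{\omega(r)}r\ge c\,\frac{\omega(R)}R .
\end{equation}

\begin{lemma}\label{dim}
Let $0<d<1$. If
\[
\limsup_{\eps\to0}\frac{\log\max\{|g_\theta(E+i\eps)|,|g_{\theta+\al}(E+i\eps)|\}}{|\log\eps|}=1-d,
\]
then $\underline d_\mu(E)=d$.
\end{lemma}

\begin{proof}
We have $\mu(B(E,\eps))\le\eps\Im(g_\theta+g_{\theta+\al})(E+i\eps)$, so $\underline d_\mu(E)\ge d$. If $\mu(B(E,r))\le Cr^{d'}$ for all $r$ and some $d'\in(d,1)$, then both Green functions are bounded by $2\int|E'-E-i\eps|^{-1}d\mu\le C\eps^{d'-1}$. This contradicts the hypothesis.
\end{proof}

\begin{lemma}\label{weights}
Let $q=q_n$, $q'=q_{n+1}$ and $a=a_{n+1}$. There are $w_1\ge\dots\ge w_a\ge0$ with
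\[
w_m\le\omega(e^{-mq}),\qquad\sum_{m\le M}w_m\le\omega(M/q')\quad(1\le M\le a),\qquad q\sum_{m\le a}w_m\ge c\,\mathfrak s_n .
\]
\end{lemma}

\begin{proof}
Write $\phi_m=\omega(e^{-mq})$. Put $w_m=\min(\phi_m,w)$, where $w\in[0,\phi_1]$ is the largest number for which the second condition holds. If $w=\phi_1$, take $M=0$ in \eqref{series}.

Otherwise the second condition is an equality for some $M$. Let $M'$ be the last index with $\phi_{M'}>w$. If $M\ge M'$, then $\sum w_m=\omega(M/q')+\sum_{m>M}\phi_m$. If $M<M'$, then $w=\omega(M/q')/M\ge c\,\omega(M'/q')/M'$ by \eqref{gauge}. In that case $\sum w_m\ge c\,\omega(M'/q')+\sum_{m>M'}\phi_m$.
\end{proof}

The third lemma holds for every irrational $\al$ and every $0<\lambda<1$. Let $p/q$ be a convergent and $q'$ the next denominator. Let $P(E,\theta)$ be the $q$-step transfer matrix at frequency $p/q$.

By (F3), the uniform upper bound for uniquely ergodic cocycles \cite{Fu}, and compactness, all transfer matrices of at most $q$ steps are bounded by $e^{o(q)}$ on $|\Im\theta|\le L_0/2\pi$. This is uniform over frequencies tending to $\al$ and energies tending to $\Sigma$. By telescoping, for such energies,
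\begin{equation}\label{tele}
\|A_q(z,\cdot)-P(E,\cdot)\|_0\le e^{o(q)}(|z-E|+1/q'),\qquad\|\partial_EP(E,\cdot)\|_0\le e^{o(q)}.
\end{equation}
The first bound also holds at every frequency between $p/q$ and $\al$. Finally, for $|E|\le5$ and any frequency, the $E$-derivative of the lifted angle of a solution after $q\ge2$ steps is
\begin{equation}\label{mono}
-\frac{u(0)^2+\dots+u(q-1)^2}{u(q)^2+u(q-1)^2}\le-c .
\end{equation}

\begin{lemma}\label{rat}
Let $q/4\le j<q/2$. Let $0<l<q$ satisfy $l\equiv jp\bmod q$, and put $\varsigma=(-1)^{q-l}$. There is $E_*$ with $\dist(E_*,\Sigma)=o(1)$ such that $\varsigma\tr P(E_*,\theta)>2$ for all real $\theta$, and
\begin{gather}
\|P(E_*,\cdot)-\varsigma I\|_0\le\lambda^je^{o(q)},\label{near}\\
|E-E_*|\le Cq\,|\N(E)-l/q|+e^{o(q)}(\lambda^j+1/q')\qquad(|E|\le5).\label{loc}
\end{gather}
The error terms are uniform in $j$.
\end{lemma}

\begin{proof}
Since $l\ne q/2$, the $l$-th gap of $\bigcup_\theta\operatorname{spec}H_{\lambda,p/q,\theta}$ is open \cite{vM,CEY}. Take $E_*$ in this gap, within $1/q$ of an endpoint. Then $\varsigma\tr P(E_*,\theta)>2$. Also $\dist(E_*,\Sigma)=o(1)$, because the union of the spectra depends continuously on the frequency.

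Let $k_*$ be the degree of the stable direction of $P(E_*,\theta)$. The displacement of this direction over $q$ steps is $\pi(q-l)$. By invariance it also lies in $\pi(k_*p+q\Z)$. Hence $k_*\equiv-j\bmod q$, and $|k_*|\ge j$.

Let $X=P-\frac12(\tr P)I$ at $E_*$, and $f=X_{11}+\frac i2(X_{12}+X_{21})$. For real $\theta$ we have $\det X<0$, that is, $|f|>\frac12|X_{12}-X_{21}|$. Thus $\|X\|\le2|f|$. Moreover, $X$ keeps distinct real eigenvalues when its antisymmetric part is shrunk to zero. So $f$ has winding number $\pm k_*$.

The convex function $\int\log|f(\theta+iy)|\,d\theta$ has slope $\mp2\pi k_*$ at $y=0$, and is at most $o(q)$ at $y=\pm L_0/2\pi$. Its value at $0$ is therefore at most $-L_0j+o(q)$. Hence $\|X(\theta_0)\|\le\lambda^je^{o(q)}$ for some real $\theta_0$. Conjugating by transfer matrices extends this bound to $\theta_0+\Z/q$.

The Fourier modes of $X$ outside $(-q/2,q/2]$ add up to at most $\lambda^{q/2}e^{o(q)}$. The other $q$ modes are recovered from the values on $\theta_0+\Z/q$ by the discrete Fourier transform. So $\|X\|_0\le\lambda^je^{o(q)}$. Since $(\frac12\tr P)^2=1-\det X$, this gives \eqref{near}.

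Let $\rho=e^{o(q)}(\lambda^j+1/q')$. We may assume that $\rho$ is small, as \eqref{loc} is trivial otherwise. By \eqref{near} and \eqref{tele}, the lift of $A_q(E_*,\theta)$ displaces every angle by $\pi(q-l)+O(\rho)$. For $E>E_*$, \eqref{mono} and (F2) give
\[
\pi q(1-\N(E))\le\pi(q-l)+C\rho-c(E-E_*).
\]
The case $E<E_*$ is symmetric.
\end{proof}

\subsection{Two propositions on one generation}\label{s32}
From now until the end of this section, $L_0>2\beta$ and $\theta$ is fixed. We identify $j\al$ with its fractional part. Put $\kappa=c_1\gamma/4$, and call $j$ \emph{resonant} for $E$ if $\|\N(E)-j\al\|<e^{-\kappa|j|}$. If $j$ is not resonant, Proposition \ref{gaps} gives $\dist(E,G_j)\ge ce^{-c_1|j|/4}$, and so
\begin{equation}\label{nonres}
\Lambda_j(E+i\eps)\le Ce^{-c_1|j|/2}\qquad(\eps\ge0).
\end{equation}

Given $t\in(0,1/2)$, put $D=13C_*/(1-2t)$ and fix an integer $K$ with
\begin{equation}\label{K}
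\kappa K\ge2D+\beta+2 .
\end{equation}
Call $k>0$ \emph{isolated} if $\|j\al\|\ge e^{-k/K}$ for all $0<|j|\le2Kk$.

\begin{proposition}\label{target}
For every large isolated $k$ there are $s_k\in[e^{-Dk},e^{-c_1k}]$ and a closed interval $J_k$, lying within $2s_k$ of $G_k$, with the following properties.
\begin{enumerate}[label=(\roman*)]
\item The interval $I_k=\N(J_k)$ satisfies $I_k\subset B(k\al,e^{-2\kappa k})$ and $|I_k|\ge e^{-Dk}$.
\item For $E\in J_k$ and $0<\eps\le1$,
\begin{gather*}
\Lambda_k(E+i\eps)\le t\,|\log\max(\eps,s_k)|+1,\\
\Re\int_{G_k}\frac{\xi_\theta(E')-\frac12}{E'-E-is_k}\,dE'\ge t\,|\log s_k|-2 .
\end{gather*}
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose that $G_j$, $j\ne k$, comes within $e^{-c_1k/2}$ of $\N^{-1}(k\al)$. Then $\|(j-k)\al\|\le Ce^{-2\kappa k}<e^{-k/K}$, so $|j|>Kk$. All such gaps together have length at most $Ce^{-c_1Kk}\le e^{-Dk}$. Proposition \ref{gaps}(iii) now gives $|G_k|\ge e^{-3C_*k}$.

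Write $G_k=(E^-,E^+)$ and put $s=s_k=|G_k|^{1/(1-2t)}$. The function $g_\theta$ is real and increasing on $G_k$. So there is $\zeta\in[E^-,E^+]$ with $\xi_\theta=1$ on $(E^-,\zeta)$ and $\xi_\theta=0$ on $(\zeta,E^+)$. Take $J_k=[E^++s,E^++2s]$ if $\zeta$ lies in the left half of the gap, and $J_k=[E^--2s,E^--s]$ otherwise.

The middle third of $J_k$ is longer than $e^{-Dk}$, so it meets $\Sigma$. By Proposition \ref{gaps}(i), $|I_k|\ge(s/3)^4\ge e^{-Dk}$, and $I_k$ lies within $Cs^\gamma\le e^{-2\kappa k}$ of $k\al$.

The first bound in (ii) follows from \eqref{one} and $|G_k|\le\max(\eps,s)^{1-2t}$. For the second, the real part at $z=E+is$ equals
\[
\log\frac{|\zeta-z|}{\sqrt{|E^--z|\,|E^+-z|}}\ge\log\frac{|G_k|/2}{\sqrt{4|G_k|\cdot3s}}\ge t\,|\log s|-2 .\qedhere
\]
\end{proof}

Let $\mathcal L_I$ denote normalized Lebesgue measure on an interval $I$.

\begin{proposition}\label{select}
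Assume $S_\al(\omega)=\infty$, and fix $t,D,K$ as above. There is $Q\ge1$ with the following property. Let $I\subset(0,1)$ be a closed interval, let $m_0\geq1$ satisfy $Qe^{-\kappa m_0}\le|I|$, and let $\eta>0$. Then there are finitely many isolated integers $k$, all as large as we wish, with $I_k\subset I$, and a convex combination $\nu_I$ of the measures $\mathcal L_{I_k}$, such that:
\begin{enumerate}[label=(\roman*)]
\item for each of these $k$, all $E\in J_k$ and $0<\eps\le1$,
\[
\sum_{m_0\le|j|\le Kk,\ j\ne k}\Lambda_j(E+i\eps)\le Ce^{-c_1m_0/2}+\eta(1+|\log\eps|),
\]
where $C$ does not depend on $t$;
\item $\nu_I(B)\le Q|B|/|I|+\eta\,\omega(|B|)$ for every interval $B$.
\end{enumerate}
\end{proposition}

\begin{proof}
\textbf{Step 1: labels and weights.} For each large $n$ we define a block of weighted labels. Write $p/q=p_n/q_n$, $q'=q_{n+1}$ and $a=a_{n+1}$.

\smallskip
\emph{Case 1: $\sum_nq_n\omega(e^{-q_n})=\infty$.} Take the labels $k=j_0\in[q/8K,q/4K]$, each with weight $\omega(e^{-q})$. Put $b_n=q\,\omega(e^{-q})$. These labels are isolated by \eqref{cf}, since $2Kk<q$.

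\smallskip
\emph{Case 2: $\sum_nq_n\omega(e^{-q_n})<\infty$.} Fix $\vartheta$ with $\max(1/4,\beta/L_0)<\vartheta<1/2$. Take the labels
\[
k=j_0+mq,\qquad\vartheta q\le j_0<q/2,\qquad K^2\le m\le a/8K,
\]
with the weights $w_m$ of Lemma \ref{weights}. Put $b_n=q\sum_{K^2\le m\le a/8K}w_m$. These labels are isolated, because $2Kk\le q'/2$ and $2q'\le e^{Kq}\le e^{k/K}$. Since the $w_m$ are non-increasing,
\[
c\,\mathfrak s_n\le16K\big(b_n+K^2q\,\omega(e^{-q})\big).
\]

In both cases $\sum b_n=\infty$, the weight of $k$ is at most $C\omega(e^{-k})$, and $\|(k-j_0)\al\|\le1/q$. If $b_n>1$, divide the weights of that block by $b_n$. So we may assume $b_n\le1$.

Keep only those $j_0$ for which $j_0\al$ lies in the middle half of $I$ and
\begin{equation}\label{keep}
\|(j_0-j)\al\|\ge2e^{-\kappa|j|}+1/q\qquad(m_0\le|j|\le\sqrt q).
\end{equation}
By uniform distribution, for large $n$ the first requirement leaves at least $2c_K|I|q$ values, with $c_K>0$ independent of $I$. By \eqref{cf}, the second removes at most $C(qe^{-\kappa m_0}+\sqrt q)$ values. If $Q$ and $n$ are large, at least $c_K|I|q$ values remain, and the corresponding $I_k$ lie in $I$.

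\smallskip
\noindent\textbf{Step 2: proof of (i).}
Non-resonant labels are controlled by \eqref{nonres}. Suppose that some $j\ne k$ with $m_0\le|j|\le Kk$ is resonant for $E\in J_k$. As $k$ is isolated, $\|\N(E)-k\al\|\le\frac12\|(k-j)\al\|$. Hence
\[
\|(k-j)\al\|<2e^{-\kappa|j|}.
\]
By \eqref{keep} this forces $|j|>\sqrt q$, and so $\|(k-j)\al\|<1/(2q)$. In Case 1 this contradicts \eqref{cf}.

In Case 2 we have $|k-j|\le q'/2$. So \eqref{cf} gives $j\equiv j_0\bmod q$ and $q/4\le|j|\le\kappa^{-1}\log(4q')$. Thus $q'\ge e^{\kappa q/5}$, and every such $j$ belongs to
\[
\mathcal C=\{j:\ j\equiv j_0\bmod q,\ |j|\le Kq\}.
\]
Let $\Gamma$ be the convex hull of the sets $\N^{-1}(j\al)$, $j\in\mathcal C$. The choice of $\vartheta$ gives $\lambda^{j_0}\le1/q'$. So \eqref{loc}, applied with the label $j_0$, yields
\[
|\Gamma|\le e^{o(q)}/q' .
\]

For $j\equiv j_0\bmod q$ and $|j|\le q'/2$, the points $j\al$ are monotone in $j$. Since $k>Kq$, the gap $G_k$ lies outside $\Gamma$. The interval between them has $d\N$-measure at least $1/(2q')$. Let $\rho$ be its length and $E_0$ its endpoint in $\Gamma$. We claim that
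\begin{equation}\label{far}
\rho\ge e^{-o(q)}/q' .
\end{equation}
We may assume $\rho\le1/q'$. Put $\rho'=\max(\rho,q'^{-3})$, and apply \eqref{Lam} at $z=E_0+i\rho'$.
\begin{itemize}
\item The gaps with $|j|>Kq$ have total length at most $q'^{-3}$, by \eqref{K}. They contribute at most $1$.
\item If $|j|\le Kq$ and $j\notin\mathcal C$, then $\|\N(E_0)-j\al\|\ge1/(2q)$. These gaps are at distance at least $q^{-C}$ from $E_0$. Together they contribute at most $C\log q$.
\item The gaps with $j\in\mathcal C$ all lie on one side of $E_0$. By \eqref{one} they contribute at most $\frac12\log(1+2|\Gamma|/\rho')$.
\end{itemize}
It follows that
\[
\frac1{2q'}\le2\rho'\sup_{\theta'}|g_{\theta'}(z)|\le e^{o(q)}\sqrt{\rho'/q'} .
\]
So $\rho'\ge e^{-o(q)}/q'>q'^{-3}$, which proves \eqref{far}.

Since $2s_k\le\rho/2$, we get from \eqref{one} and \eqref{far} that
\[
\sum_{j\in\mathcal C}\Lambda_j(E+i\eps)\le\min\{o(q),\ |\Gamma|/\eps\}.
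\]
For large $n$ this is at most $\eta|\log\eps|$ when $\eps\le q'^{-1/2}$, and at most $\eta$ otherwise. This proves (i).

\smallskip
\noindent\textbf{Step 3: proof of (ii).}
Use the blocks $n_1\le n\le n_2$, with $n_1$ large, and put $T=\sum_{n_1}^{n_2}b_n$. Let $\nu^*$ be the weighted sum of the measures $\mathcal L_{I_k}$. A label occurs in at most three blocks. The total mass of $\nu^*$ is at least $c_K|I|T$, and $T$ can be made arbitrarily large. So it suffices to prove
\begin{equation}\label{star}
\nu^*(B)\le C\big(T\rho+\omega(\rho)\big),\qquad\rho=|B|\le1,
\end{equation}
and to normalize. In this step $C$ may depend on $D$ and $K$.

Each $j_0$ in block $n$ carries total weight $b_n/q_n$, supported within $2/q_n$ of $j_0\al$. By \eqref{cf}, the block gives $B$ mass at most $Cb_n(\rho+1/q_n)$. Put $\rho_1=\rho^{\kappa/D}$. The blocks with $q_n\ge1/\rho_1$ then contribute at most $C(T\rho+\rho_1)$, which is allowed by \eqref{gauge}.

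Consider the remaining blocks, and let $n_*$ be the last of them. There are at most $C|\log\rho|$ labels with $e^{-Dk}\ge\sqrt\rho$, and each has $\mathcal L_{I_k}(B)\le\sqrt\rho$. They contribute at most $C\omega(\rho)$. Every other label has weight at most $C\omega(\rho)$. It contributes only if $k\al$ lies in the $\rho_1$-neighbourhood $B'$ of $B$, and $|B'|\le3\rho_1<3/q_{n_*}$. By \eqref{cf}, only boundedly many $k<q_{n_*}$ have $k\al\in B'$.

This leaves block $n_*$ in Case 2. Boundedly many $j_0$ are involved. For each of them, at most $M=1+\lfloor6\rho_1q_{n_*+1}\rfloor$ values of $m$ give a point of $B'$. If $M=1$, the weight is at most $C\omega(\rho)$. If $M>1$, Lemma \ref{weights} bounds the total weight by $\omega(12\rho_1)\le C\omega(\rho)$. This proves \eqref{star}.
\end{proof}

\subsection{The Cantor subset}\label{s33}
Assume $S_\al(\omega)=\infty$, and fix $d$ and $O$. Choose a non-decreasing sequence $t_i\in(0,1/2)$ with limit $1-d$. Let $D_i,K_i,Q_i$ be the corresponding constants, and put $\eta_i=2^{-i}/Q_{i+1}$.

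Level $0$ is a closed interval $I\subset(0,1)$ of positive length with $\N^{-1}(I)\subset O$, together with an integer $m_0$ such that $Q_1e^{-\kappa m_0}\le|I|$.

Suppose that level $i-1$ has been built. By \eqref{gauge} we can choose $r_i>0$, with $r_i\le r_{i-1}/2$ if $i>1$, such that every interval $I'$ of level $i-1$ satisfies
\begin{equation}\label{ri}
Q_i\rho/|I'|\le\eta_i\,\omega(\rho)\qquad(\rho\le3r_i).
\end{equation}
Apply Proposition \ref{select} to each $I'$, with $t_i$ and $\eta_i$. The resulting intervals $I_k$ are the children of $I'$, and they form level $i$. To the child $I_k$ we attach the integer $m_0=K_ik+1$. We take the labels $k$ so large that they exceed the integer $m_0$ of the parent and
\begin{equation}\label{fast}
|I_k|\le r_i,\qquad e^{D_ik}\ge Q_{i+1},\qquad k\ge i\sum_{i'<i}K_{i'}k_{i'},
\end{equation}
where $k_1,\dots,k_{i-1}$ are the labels of the ancestors. By \eqref{K}, $Q_{i+1}e^{-\kappa K_ik}\le e^{-D_ik}\le|I_k|$, so the construction can continue. We do not need the intervals of one level to be disjoint.

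Each infinite branch $k_1<k_2<\cdots$ determines a point $x\in\bigcap_iI_{k_i}$.

\begin{lemma}\label{inside}
If $x\notin\al\Z+\Z$, then $\N^{-1}(x)$ is a single point $E$, and $E\in\Sigma(d)\cap O$.
\end{lemma}

\begin{proof}
By (F2), $\N^{-1}(x)$ is a single point $E\in\Sigma\cap O$, and $E$ lies in the closure of no $G_j$. Hence $E\in J_{k_i}$ for all $i$, and each $\Lambda_j(E+i\eps)$ is bounded in $\eps$. For any $i_0$, Proposition \ref{select}(i) at the levels beyond $i_0$ gives
\[
\sum_{j\notin\{k_1,k_2,\dots\}}\Lambda_j(E+i\eps)\le C(E,i_0)+2^{-i_0}|\log\eps| .
\]
So this sum is $o(|\log\eps|)$.

Now let $e^{-c_1k_{i+1}}<\eps\le e^{-c_1k_i}$. The labels $k_{i'}$ with $i'>i$ contribute at most $\sum_{i'>i}|G_{k_{i'}}|/\eps\le C$. By Proposition \ref{target} and \eqref{fast}, those with $i'<i$ contribute at most $k_i/i=o(|\log\eps|)$. Therefore, by \eqref{product}, uniformly in the phase $\theta'$,
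\[
\log|g_{\theta'}(E+i\eps)|=\Re\int_{G_{k_i}}\frac{\xi_{\theta'}(E')-\frac12}{E'-E-i\eps}\,dE'+o(|\log\eps|).
\]
By Proposition \ref{target}(ii) this is at most $(t_i+o(1))|\log\eps|$. For large $i$ the value $\eps=s_{k_i}$ lies in the range considered. For this $\eps$ and $\theta'=\theta$, the expression is at least $(t_i-o(1))|\log\eps|$. Lemma \ref{dim} gives $\underline d_\mu(E)=d$.
\end{proof}

\subsection{Mass distribution and Hausdorff measure}\label{s34}
The coefficients of the convex combinations $\nu_{I'}$ define a probability measure on the set of branches. Let $\nu$ be its image under the map sending a branch to $x$. Let $\nu_i$ be the sum of the measures $\mathcal L_{I'}$ over level $i$, weighted by the probabilities of the nodes.

By Proposition \ref{select}(ii) and \eqref{ri}, $\nu_i(B)\le2\eta_i\omega(|B|)$ whenever $|B|\le3r_i$. Now apply Proposition \ref{select}(ii) to $B\cap I'$, for each $I'$ of level $i$, and average. For the same $B$ we get
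\[
\nu_{i+1}(B)\le Q_{i+1}\nu_i(B)+\eta_{i+1}\omega(|B|)\le3\cdot2^{-i}\omega(|B|).
\]
If $r_{i+1}\le|B|\le r_i$, every interval of level $i+1$ that meets $B$ lies in the concentric interval $3B$. So $\nu(B)\le\nu_{i+1}(3B)\le C2^{-i}\omega(|B|)$. Thus $\nu(B)=o(\omega(|B|))$ uniformly as $|B|\to0$.

In particular $\nu$ has no atoms. By Lemma \ref{inside}, its image $\tilde\nu$ under $\N^{-1}$ is a probability measure carried by $\Sigma(d)\cap O$. By H\"older continuity of $\N$ and \eqref{gauge},
\[
\tilde\nu(B)\le\nu(\N(B))=o\big(\omega(C|B|^\gamma)\big)=o(\omega(|B|)).
\]
The mass distribution principle gives $\Hm^\omega(\Sigma(d)\cap O)=\infty$. This proves Theorem \ref{main}(2). \qed

\subsection{Proof of Theorem \ref{main}(1)}\label{s35}
Let $E\in\Sigma$ have only finitely many resonant labels, and let $\N(E)\notin\al\Z+\Z$. The second condition excludes only countably many points of $\Sigma$. By \eqref{nonres}, $\int_\G|E'-E|^{-1}dE'<\infty$. By \eqref{product} and dominated convergence, the Poisson integral of $\mu$ at $E+i\eps$ has a finite positive limit. This gives $\mu(B(E,r))\le C_Er$. The region $|E'-E|>R\eps$ then contributes $O(1/R)$ to the Poisson integral, so also $\mu(B(E,r))\ge c_Er$ for small $r$. Hence $d_\mu(E)=1$.

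It remains to cover the energies with infinitely many resonant labels. Write $q=q_n$ and $q'=q_{n+1}$, and let $M$ attain the minimum in \eqref{series}. Every $k\in[q,q')$ has the form $j+mq$, with $0\le j<q$ and $1\le m\le a_{n+1}$.

If $M\geq1$ and $j$ is fixed, the arcs $B(k\al,e^{-\kappa k})$ with $m\le M$ lie in one arc of length $M/q'+2e^{-\kappa q}$. This length is at most $3(M/q')^c$, because $\beta<\infty$. Cover the arcs with $m>M$ individually, and treat negative $k$ in the same way. By \eqref{gauge}, the resulting cover has $\omega$-sum at most $C\mathfrak s_n$. As $\mathfrak s_n\to0$, the lengths of its arcs tend to zero.

For a short closed interval $I$, the lower bound in Proposition \ref{gaps}(i) shows that every point of $\Sigma\cap\N^{-1}(I)$ is within $2|I|^{1/4}$ of the minimum or the maximum of this set. So we can pull the cover back to $\Sigma$ and lose only a constant factor. For every large $n_0$, the energies in question therefore have a cover with $\omega$-sum at most $C\sum_{n\ge n_0}\mathfrak s_n$. They form an $\Hm^\omega$-null set. \qed

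\subsection{Proof of Corollary \ref{cor}}\label{s36}
(a) For $s>1$, the choice $M=0$ gives $\mathfrak s_n\le Cq_n^{1-s}$, which is summable. For $s\le1$, we have $\mathfrak s_n\ge q_n\min\{\omega_s(e^{-q_n}),\omega_s(1/q_{n+1})\}\ge c$, since $\beta<\infty$. The statements on dimension follow because $\Hm^{\omega_2}(\Sigma\setminus\Sigma(1))=0$ and $|\Sigma|>0$.

(b) Here $q_n\omega(1/q_{n+1})\ge cq_n(\log q_{n+1})^{-C}\to\infty$. So for large $n$, $\min(1,\mathfrak s_n)$ is unchanged if we allow only $M=0$ in \eqref{series}. The term with $M=0$ is comparable to $\sum\omega(e^{-k})$ over $q_n\le k<(a_{n+1}+1)q_n$. These ranges cover all large integers with bounded overlap. Finally, $\sum_k\omega(e^{-k})$ converges if and only if $\int_0^1\omega(r)\,dr/r$ does.

(c) The first claim follows from (b). For the second, put $v=q_n/\sqrt{\log q_n}$ and take $M=\lceil a_{n+1}e^{-v}\rceil$. For large $n$ we have $M/q_{n+1}\le e^{-v}$ and $\log M\ge cq_n$. Hence
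\[
\mathfrak s_n\le\frac{q_n}{v\log v}+\frac v{\log M}\le\frac C{\sqrt{\log q_n}}\le\frac C{\sqrt{q_{n-1}}},
\]
which is summable. \qed

\section{Proof of Theorem \ref{sharp}}

Part (1) is contained in Proposition \ref{gaps}(i). For part (2), assume $0<L_0<2\beta\le\infty$. Fix $\theta$ and an open interval $O$ that meets $\Sigma$. There are $\sigma>0$ and infinitely many convergents $p/q$, with next denominator $q'$, such that
\begin{equation}\label{above}
\eta q'\ge\max\{q'^\sigma,e^{4\sigma q}\},\qquad\eta:=\lambda^{q/2}.
\end{equation}
We work along these convergents and use Chambers' formula (see \cite{ALSZ}),
\[
\tr P(E,\theta')=\Delta(E)-2\eta^2\cos2\pi q\theta'.
\]

\subsection{An interval near a band edge}
Fix a compact interval $I$ of positive length in the interior of $\N(O)$. Translation by $(1,\al)$ is minimal on $\Z/2\Z\times\R/2\Z$. So we can find $j<q/2$, with $j=q/2-O(1)$, such that $j\al\in I\bmod 1$ and both $j$ and $\lfloor j\al\rfloor$ have prescribed parities. In Lemma \ref{rat} we then have $l=jp-q\lfloor j\al\rfloor$. As $p$ and $q$ are not both even, we can prescribe the sign $\varsigma$. We choose it so that
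\begin{equation}\label{sign}
\varsigma\cos2\pi q\theta\ge0 .
\end{equation}
By \eqref{loc}, the energies $E_*$ stay in a compact subset of $O$ for large $q$.

Consider a phase at which $\tr P=\Delta$. By \eqref{near} and \eqref{mono}, the rotation angle of $\varsigma P$ at this phase passes from $0$ to at least $10\eta$ as $E$ increases from $E_*$ to some $E_*+\eta e^{o(q)}$. So this range contains an interval $J$ that $\varsigma\Delta$ maps onto $[2-\eta^2,2-\eta^2/2]$. By \eqref{tele}, \eqref{near} and Bernstein's inequality,
\begin{equation}\label{C1}
\|P(E,\cdot)-\varsigma I\|_{C^1}\le\eta e^{o(q)}\qquad(E\in J).
\end{equation}
The matrix $P^{-1}\partial_EP$ has trace zero. Hence $|\Delta'|=|\tr((P-\varsigma I)P^{-1}\partial_EP)|\le\eta e^{o(q)}$ on $J$, and so $|J|\ge\eta e^{-o(q)}$.

\subsection{The mass of the interval}
Let $E\in J$. By \eqref{sign}, $2-3\eta^2\le\varsigma\tr P(E,\theta)\le2-\eta^2/2$. With \eqref{C1}, this shows that all powers of $P(E,\theta)$ are bounded by $e^{o(q)}$.

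Put $m_1=\lfloor\eta^{-1}e^{\sigma q}\rfloor\le q'$. For $0\le m\le m_1$, \eqref{tele}, \eqref{C1} and \eqref{above} give
\[
\|A_q(E,\theta+mq\al)-P(E,\theta)\|\le e^{o(q)}\,\frac{1+\eta m_1}{q'}\le\frac{e^{-\sigma q}}{m_1}.
\]
Consequently $\|A_n(E,\theta)\|\le e^{o(q)}$ for all $0\le n\le qm_1$ and $E\in J$.

Take a non-zero solution at the midpoint $E_0$ of $J$, and multiply it by a tent function supported in $[1,m_1]$. The resulting vector $\psi$ satisfies
\[
\|(H_\theta-E_0)\psi\|\le e^{o(q)}\|\psi\|/m_1\le|J|\,\|\psi\|/4 .
\]
So $\|1_J(H_\theta)\psi\|\ge\|\psi\|/2$, and $\mu_{\delta_n}(J)\ge1/(4m_1)$ for some $1\le n\le m_1$. We have $\delta_n=f_0(H_\theta)\delta_0+f_1(H_\theta)\delta_1$, where the polynomials $f_0,f_1$ are entries of a transfer matrix. They are bounded by $e^{o(q)}$ on $J$. Therefore
\begin{equation}\label{mass}
\mu(J)\ge e^{-o(q)}/m_1\ge q'^{-2}.
\end{equation}

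\subsection{Concentration of the mass}
Let $E\in J$ and $|z-E|\le1/q'$. There is an arc of length $1/(5q)$ on which $\varsigma\cos2\pi q\theta'\le-3/4$, and the same holds on its translates by $\Z/q$. On these arcs $\varsigma\tr P(E,\theta')\ge2+\eta^2/2$. By \eqref{C1}, $P$ is diagonalized there by a matrix which, together with its inverse, has $C^1$ norm at most $e^{o(q)}$. In these coordinates, \eqref{tele} gives
\[
A_q(z,\theta')=\varsigma\operatorname{diag}(e^{\rho},e^{-\rho})+O(e^{o(q)}/q'),\qquad c\eta\le\rho=\rho(\theta')\le C\eta .
\]
The error is $o(\eta)$ by \eqref{above}. So a vector whose first coordinate is the larger one keeps this property and grows by a factor $e^{c\eta}$ at each forward step. Any other vector behaves in the same way backwards.

Starting from any phase and moving in either direction, the orbit under $q\al$ crosses a whole arc within $n_0\le Cq'$ lattice sites. The crossing takes at least $cq'/q$ steps. Put $M=\eta q'/q\ge q'^{\sigma/2}$. In the middle of the crossing, every solution is at most $e^{-c_3M}$ times its maximum over the crossing, for a fixed $c_3>0$.

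Now take $\eps=e^{-c_3M/10}$ and $z=E+i\eps$. The half-line resolvent has norm at most $1/\eps$, so $|u_+(n')|\le|u_+(n)|/\eps$ whenever $n'\ge n$. Using this before and after the middle of the crossing, we obtain, for every phase,
\begin{equation}\label{decay}
|u_+(n)|\le\eps^8|u_+(m)|\qquad(n\ge n_0,\ m=0,1).
\end{equation}
The same holds for $u_-$ on the left.

By \eqref{decay} and the resolvent identity, $G_\theta(m,m;z)$ differs by $O(\eps^6)$ from the Green function of the restriction of $H_\theta$ to $[-n_0,n_0]$, for $m=0,1$. Suppose that $E\in J$ is at distance at least $\eps^{1/4}$ from the $2n_0+1$ eigenvalues of this restriction. Then $\Im G_\theta(m,m;z)\le2\eps^{1/2}$, so $\mu(B(E,\eps))\le4\eps^{3/2}$. The set of all such $E$ has $\mu$-measure at most $C\eps^{1/2}$.

By \eqref{mass}, the $\eps^{1/4}$-neighbourhood of one of the eigenvalues meets $J$ in a set of $\mu$-measure at least $q'^{-4}$. With $r=3\eps^{1/4}$, we have found $E\in\Sigma\cap O$ such that
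\[
\frac{\log\mu((E-r,E+r))}{\log r}\le\frac{C\log q'}M\longrightarrow0 .
\]
Since $O$ was arbitrary, for every integer $N\geq1$ the relatively open set
\[
\{E\in\Sigma:\ \mu((E-r,E+r))>r^{1/N}\text{ for some }r<1/N\}
\]
is dense in $\Sigma$. The intersection of these sets is a dense $G_\delta$ contained in $\Sigma(0)$.

Finally, \eqref{decay} and (F1) give $L(E+i\eps)\ge8|\log\eps|/n_0\ge1/q'$ on $J$. By \eqref{mass}, $J$ contains a point $E\in\Sigma$, and there $L(E)=0$. If $\N$ were H\"older continuous on $O$, the Thouless formula would give $L(E+i\eps)\le C\eps^c$. This is impossible, because $\eps\le\exp(-cq'^{\sigma/2})$. \qed

\end{document}
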